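\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Orders of automorphisms of K3 surfaces over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every field $k$, of any characteristic, we determine the finite orders of the $k$-automorphisms of K3 surfaces over $k$. Over $\QQ$ and over $\RR$ they are $1,\dots,8,10,12$. Keum had solved this problem for algebraically closed fields of characteristic different from $2$ and $3$.
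\end{abstract}

\maketitle

\section{Introduction}

For a field $k$, let $\Ord(k)$ be the set of positive integers $N$ such that some K3 surface over $k$ has an automorphism of order $N$ defined over $k$. Keum \cite{Ke} found this set when $k$ is algebraically closed of characteristic $p\ne2,3$. It consists of the $N$ with $\phi(N)\le20$, apart from a few multiples of $p$; here $\phi$ is Euler's function. We remove both hypotheses on $k$. Put
\begin{gather*}
E_2=\{16,24,32,40,48,60\},\quad E_3=\{27,36,54,60\},\quad E_5=\{25,50,60\},\\
E_{11}=\{44\},\qquad E_p=\{p,2p\}\ \ (p=13,17,19),
\end{gather*}
and $E_p=\emptyset$ in every other characteristic, including $0$. We write $\zeta_n$ for a primitive $n$-th root of unity.

\bigskip\noindent\textbf{Main Theorem.} {\itshape Let $k$ be a field of characteristic $p\ge0$. If $\phi(N)>20$ or $N\in E_p$, then $N\notin\Ord(k)$. For the remaining $N$ the following hold.
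\begin{enumerate}
\item If $N\le8$ or $N=10,12$, then $N\in\Ord(k)$.
\item In the cases listed below, $N\in\Ord(k)$ if and only if $k$ contains what is indicated.
\[
\begin{array}[t]{c|l}
\multicolumn{2}{c}{p\nmid N}\\ \hline
N&k\text{ contains}\\ \hline
14&\sqrt{-7}\\
15&\zeta_3\text{ or }\zeta_5\\
20&\zeta_4\\
21&\zeta_3\\
24&\zeta_8,\text{ or }\zeta_{12},\text{ or both }\zeta_3\text{ and }\sqrt{-2}\\
28&\zeta_4\text{ and }\sqrt{-7}\\
30&\zeta_5,\text{ or both }\zeta_3\text{ and }\sqrt5\\
42&\zeta_3\text{ and }\sqrt{-7}\\
60&\zeta_{12}\text{ and }\sqrt5
\end{array}
\qquad
\begin{array}[t]{c|c|l}
\multicolumn{3}{c}{p\mid N}\\ \hline
p&N&k\text{ contains}\\ \hline
2&14&\text{no condition}\\
2&20,\,30&\FF_4\\
3&15,\,30&\FF_9\\
5&15&\text{no condition}
\end{array}
\]
\item In all other cases, $N\in\Ord(k)$ if and only if $\zeta_{N'}\in k$, where $N'$ is the largest divisor of $N$ not divisible by $p$.
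\end{enumerate}}

\begin{corollary}
Let $O=\{1,2,3,4,5,6,7,8,10,12\}$.
\begin{enumerate}
\item $\Ord(k)=O$ for every subfield $k$ of $\RR$.
\item $\Ord(k)=O$ for every quadratic field except $\QQ(\sqrt{-1})$, $\QQ(\sqrt{-3})$, $\QQ(\sqrt{-7})$, for which one must add $\{20\}$, $\{15,21\}$, $\{14\}$ respectively.
\item $\Ord(\FF_2)=O\cup\{14\}$ and $\Ord(\FF_3)=O\cup\{9,18\}$.
\item If $k$ is algebraically closed of any characteristic $p$, then $\Ord(k)=\{N:\phi(N)\le20\}\setminus E_p$.
\end{enumerate}
\end{corollary}

An automorphism multiplies the regular $2$-form by a constant, its \emph{multiplier}, and is \emph{symplectic} if this constant is $1$. An automorphism of order $N$ is \emph{wild} if $p\mid N$ and \emph{tame} otherwise; in characteristic $0$ it is always tame. The multiplier of a $k$-automorphism lies in $k$, but this is not the only obstruction. For instance, over $\CC$ there are automorphisms of order $14$ with multiplier $-1$, and none of them can be defined over $\RR$. In the other direction, the order $21$ already occurs over $\QQ(\zeta_3)$.

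Most earlier work concerns algebraically closed fields. Over $\CC$, symplectic automorphisms were classified by Nikulin \cite{Ni}, and all finite group actions, with the help of a computer, by Brandhorst and Hofmann \cite{BH}. For symplectic groups in positive characteristic see Dolgachev--Keum \cite{DK} and Ohashi--Sch\"utt \cite{OS}. In characteristics $2$ and $3$, \cite{Ke} treats only the tame orders; part (4) of the corollary confirms the expectation of \cite{Ke2} that $66$ is the maximum there too. Over arbitrary fields, Bright, Logan and van Luijk \cite{BLL} proved finiteness theorems for automorphism groups, but we know of no earlier determination of $\Ord(k)$ for $\QQ$, $\RR$ or a finite field. The corresponding question for the plane Cremona group is studied in \cite{DI,Se}.

The proof is divided into the tame case (Sections 3 and 4) and the wild case (Sections 5--8). Most of the examples over small fields are twists of diagonal actions. The tame obstructions come from the action of the Galois group on the tangent eigenvalues at fixed points, which we control by the holomorphic Lefschetz formula. In the wild case, an automorphism of order $p$ either acts non-trivially on the formal Brauer group, or gives a lattice of small determinant without roots. We restrict such lattices by the sphere packing bounds of Cohn and Elkies \cite{CE}, and apply this alternative both to the surface and to its symplectic quotients. This part uses the Tate conjecture for K3 surfaces, which is a theorem.

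\bigskip\noindent\textbf{Notation.}
$X$ is a K3 surface over $k$, and $g$ is a $k$-automorphism of finite order $N$ with multiplier $\zeta$. Points, curves and cohomology are taken over $\bar k$.
\begin{itemize}
\item $\ord(g)=m.n$, as in \cite{Ke}: $N=mn$ and $\zeta$ has order $n$. Thus $\zeta_n\in k$.
\item $X^g$: the fixed locus. $H^2$: the second $\ell$-adic cohomology of $X$.
\item $\Tr(g|H^*(Z))$: the alternating sum of the traces on the $\ell$-adic cohomology of $Z$.
\item $\prod\Phi_d^{a_d}$: the characteristic polynomial of $g$ on $H^2$, where $\Phi_d$ is the $d$-th cyclotomic polynomial. The kernel of $\Phi_d(g)$ is the \emph{$\Phi_d$-part}.
\item $\Gamma_m\subset(\ZZ/m)^*$, for $p\nmid m$: the Galois group of $k(\zeta_m)/k$.
\end{itemize}

\section{Preliminaries}

We collect the results of \cite{Ke} that we need (Proposition 2.1, Theorem 1.4, Proposition 2.5, Lemmas 2.6 and 4.2--4.8, and Section 5 there). Part (2) is due to \cite{Ni,DK}.

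\begin{proposition}\label{keum}
\begin{enumerate}
\item $g$ has order $N$ on $H^2$ and fixes an ample class. Its characteristic polynomial is integral, and is the same for all $\ell\ne p$ and for crystalline cohomology.
\item A tame symplectic automorphism $h$ has order at most $8$. For the orders $2,\dots,8$ it has $8,6,4,4,2,3,2$ fixed points, and $\dim(H^2)^h=14,10,8,6,6,4,4$. The minimal resolution of $X/\langle h\rangle$ is a K3 surface.
\item Let $g$ be tame, $\ord(g)=m.n$. Then $\phi(N)\le20$. Moreover $m=1$, or $n=1$, or $m=2$ and $n$ is odd, or $(m,n)$ is in the table
\[
\begin{array}{c|c|c|c|c|c|c|c|c}
n&2&3&4&5&6&7,14&8,12&10\\ \hline
m&2,\dots,7&3,4,5,7,8&2,3,5,7&3,4&2,3,4,5,7&3&2,3,5&2,3
\end{array}
\]
\end{enumerate}
\end{proposition}

\begin{proposition}[{\cite[Theorem 3.2]{DL}}]\label{DL}
Let $v,s$ be commuting automorphisms of a projective scheme $Z$ over $\bar k$, where $p>0$, of order a power of $p$ and prime to $p$ respectively. Then $\Tr(vs|H^*(Z))=\Tr(v|H^*(Z^s))$. If $Z^s$ is finite, this is the number of fixed points of $vs$.
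\end{proposition}

For tame $g$ and $P\in X^g$, let $\alpha_P,\beta_P$ be the eigenvalues of $g$ on the tangent space at $P$. The group $\langle g\rangle$ acts faithfully on this space, and $\alpha_P\beta_P=\zeta$. We identify $\mu_N(\bar k)$ with $\mu_N(\CC)$ by any group isomorphism. The holomorphic Lefschetz formula then holds in every characteristic as an equality of complex numbers, the traces being Brauer traces.

\begin{proposition}[\cite{Don,BFQ}]
If $g$ is tame and $X^g$ is finite, then
\begin{equation}\label{lef}
\sum_{P\in X^g}\frac1{(1-\alpha_P)(1-\beta_P)}=1+\zeta^{-1}.
\end{equation}
\end{proposition}

Put $c(\alpha)=(1+\alpha)/(1-\alpha)$ and $c(1)=0$, so that $c(e^{i\theta})=i\cot(\theta/2)$ and $c(\alpha^{-1})=-c(\alpha)$. Multiplying \eqref{lef} by $2(1-\zeta)$ gives
\begin{equation}\label{cot}
\sum_{P\in X^g}\bigl(c(\alpha_P)+c(\beta_P)\bigr)=2(\zeta^{-1}-\zeta).
\end{equation}
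We compute traces between cyclotomic fields by the elementary identity
\begin{equation}\label{dist}
\sum_{\xi^d=1}c(x\xi)=d\,c(x^d).
\end{equation}

\begin{lemma}\label{galois}
If $g$ is tame and $X^g$ is finite, the list of the pairs $\{\alpha_P,\beta_P\}$, with multiplicities, is stable under $\Gamma_N$.
\end{lemma}

\begin{proof}
An automorphism $\gamma$ of $\bar k/k$ permutes $X^g$, and the eigenvalues at $\gamma P$ are $\gamma\alpha_P,\gamma\beta_P$.
\end{proof}

\begin{lemma}\label{local}
Let $g$ be tame.
\begin{enumerate}
\item If $\ord(g)=5.1$, each of the two pairs $\{\zeta_5^a,\zeta_5^{-a}\}$, $a=1,2$, occurs twice. If $\ord(g)=7.1$, each of the three pairs $\{\zeta_7^a,\zeta_7^{-a}\}$, $a=1,2,3$, occurs once.
\item If $\ord(g)=2.2$ or $4.2$, there are two possible pairs, and they occur equally often.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The sum in \eqref{lef} is $2$. For order $5$ it has four terms, each equal to $\frac12\pm\frac{\sqrt5}{10}$. For order $7$ it has three terms, each approximately $1.328$, $0.409$ or $0.263$.

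(2) The pairs are $\{i,i\}$, $\{-i,-i\}$, respectively $\{\zeta_8,\zeta_8^3\}$, $\{\zeta_8^{-1},\zeta_8^{-3}\}$. Their contributions to \eqref{cot} are opposite and non-zero, and the right side is $0$.
\end{proof}

\section{Examples of Automorphisms}

In this section we construct the tame automorphisms in the Main Theorem. Replacing $k$ by a subfield, we may assume in all examples that $k$ is algebraic over its prime field, hence perfect. An equation stands for the minimal smooth model of the surface it defines. Birational automorphisms of a K3 surface are regular.

A Weierstrass equation with coefficients $A_j\in k[t]$, $\deg A_j\le2j$, and discriminant $\Delta\ne0$ defines a K3 surface if it is minimal everywhere, that is, if it has only rational double points. At $t=\infty$ one uses the coefficients $t^{-2j}A_j$. Minimality holds if $\Delta$, viewed as a form of degree $24$, has no zero of order $\ge12$. Equations containing negative powers of $t$ are brought to this shape by replacing $A_j$ with $t^jA_j$.

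\begin{lemma}\label{twist}
Let $p\nmid m$ and $G\subset(\ZZ/m)^*$ be a subgroup. Suppose that $\mu_m\rtimes G$ acts over $k$ on a K3 surface, $\mu_m$ acting faithfully, and commutes with a $k$-automorphism $f$ of finite order prime to $m$. If $\Gamma_m\subset G$, then $m\cdot\ord(f)\in\Ord(k)$.
\end{lemma}

\begin{proof}
Twist the surface by the cocycle $\Gamma_m\to G$, $j\mapsto j^{-1}$. The twisted Galois action fixes $f$ and every element of $\mu_m(\bar k)$.
\end{proof}

For $p\ne2$ the inclusions $\Gamma_5\subset\{\pm1\}$, $\Gamma_7\subset\{1,2,4\}$, $\Gamma_8\subset\{1,3\}$ mean that $k$ contains $\sqrt5$, $\sqrt{-7}$, $\sqrt{-2}$ respectively.

\begin{example}[Orders $7,8,10,12$]\label{small}
On the following Tate normal forms \cite{Ku} the section $(0,0)$ has order $7$, $8$, $5$:
\[
\begin{array}{ll}
y^2+(1+t-t^2)xy-by=x^3-bx^2,& b=t^3-t^2,\\
y^2+(t-b)xy-bt^3y=x^3-bt^2x^2,& b=(2t-1)(t-1),\\
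y^2+(1-b)xy-by=x^3-bx^2,& b=t^2-t.
\end{array}
\]
The discriminants are
\[
t^7(t-1)^7(t^3-8t^2+5t+1),\quad t^8(t-1)^8(2t-1)^4(8t^2-8t+1),\quad b^5(b^2-11b-1).
\]
So all three surfaces are K3 in every characteristic (for $p$-power torsion, cf.\ \cite{IL}). Translation gives the orders $7$ and $8$. On the third surface the translation commutes with $t\mapsto1-t$, which gives the order $10$.

For $p\ne2,3$, the surface $y^2+(t^5-t)y=x^3$ is K3. The automorphism
\[
(t,x,y)\mapsto\Bigl(\frac{t-1}{t+1},\ \frac{4x}{(t+1)^4},\ \frac{-8y}{(t+1)^6}\Bigr)
\]
has order $4$ and commutes with translation by the $3$-torsion section $(0,0)$. This gives the order $12$. For $p=3,2$ see Examples \ref{ex3} and \ref{ex2}. Part (1) of the Main Theorem follows.
\end{example}

\begin{example}\label{twisted}
Let $p\nmid N$. We apply Lemma \ref{twist} to the following K3 surfaces; $\xi$ denotes an element of $\mu_m$.
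\begin{enumerate}
\item $N=14,28$. On the smooth quartic $w^4=x^3y+y^3z+z^3x$, let $\mu_7$ act by $(\xi x,\xi^4y,\xi^2z,w)$, and let $G=\{1,2,4\}$ permute $x,y,z$ cyclically. Let $f$ multiply $w$ by $-1$, respectively by $\zeta_4$.

\item $N=20$, $\zeta_4\in k$. On the quartic $\sum_{j\in\ZZ/4}z_j^3z_{j+1}=0$, let $\mu_5$ act by $z_j\mapsto\xi^{2^j}z_j$, let $G=(\ZZ/5)^*$ shift the indices, and let $f:z_j\mapsto\zeta_4^jz_j$. The quartic is smooth: at a singular point $z_{j-1}^3=-3z_j^2z_{j+1}$ for all $j$, so no $z_j$ vanishes and $3^4=1$.

\item $N=24$, $\zeta_8\in k$. On $y^2=x^3+(t^3+t^{-3})x$, let $\mu_3$ act by $t\mapsto\xi t$ and $G=\{\pm1\}$ by $t\mapsto t^{\pm1}$, and let $f(t,x,y)=(-t,\zeta_8^2x,\zeta_8^3y)$.

\item $N=24$, $\zeta_3,\sqrt{-2}\in k$. On the smooth double plane $w^2=xy(x^4+y^4)+z^6$, let $\mu_8$ act by $(\xi x,\xi^3y,z,w)$, let $G=\{1,3\}$ exchange $x$ and $y$, and let $f:z\mapsto\zeta_3z$.

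\item $N=30$, $\zeta_5\in k$. The double plane $w^2=x(x^5+y^4z+yz^4)$ has five nodes. Let $\mu_3$ act by $(x,\xi y,\xi^{-1}z,w)$, let $G=\{\pm1\}$ exchange $y$ and $z$, and let $f=(\zeta_5x,y,z,-\zeta_5^3w)$.

\item $N=30,60$, $\sqrt5\in k$. On $y^2=x^3+t^5+t^{-5}$, which is the surface of \cite[Example 3.2]{Ke} over $\bar k$, let $\mu_5$ and $G=\{\pm1\}$ act as in (3). Let $f(t,x,y)=(t,\zeta_3x,-y)$, respectively $(-t,-\zeta_3x,\zeta_4y)$.
\end{enumerate}
\end{example}

\begin{example}[Orders $21,42$]\label{ex21}
Let $p\ne3,7$ and $\zeta_3\in k$. In $\PP^2\times\PP^2$, with coordinates $(z_0:z_2:z_4)$, $(z_1:z_3:z_5)$ indexed by $\ZZ/6$, consider
\[
z_0z_1^2+z_2z_3^2+z_4z_5^2=0,\qquad z_1z_2^2+z_3z_4^2+z_5z_0^2=0.
\]
A linear relation between the two differentials at a point reads $b_jz_{j+1}^2=-2b_{j-1}z_{j-1}z_j$ for all $j$, where $b_j$ depends only on the parity of $j$ and $(b_0,b_1)\ne0$. It forces first $b_0b_1\ne0$, then $z_j\ne0$ for all $j$, and then $2^6=1$, which is false. So this complete intersection is a smooth K3 surface.

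Let $\mu_7$ act by $z_j\mapsto\xi^{3^j}z_j$, let $G=(\ZZ/7)^*$ shift the indices, and let $f:z_j\mapsto\zeta_3^jz_j$. Lemma \ref{twist} gives $21\in\Ord(k)$. If $p\ne2$, the covering involution of the first projection commutes with $\mu_7$, with $f$ and with the even shifts. So $42\in\Ord(k)$ if moreover $\sqrt{-7}\in k$.
\end{example}

\begin{example}[Orders $15,24$]\label{ex15}
Let $p\ne2,3,5$ and $\zeta_3\in k$. The surface
\[
\textstyle\sum_{j=1}^5x_j=\sum_{j=1}^5x_j^2=0,\qquad w^3=\sum_{j=1}^5x_j^3
\]
in $\PP^5$ is a smooth K3 surface. Indeed, at a singular point the $x_j$ would take at most two values, which the first two equations forbid. A cyclic permutation of the $x_j$, composed with $w\mapsto\zeta_3w$, has order $15$.

For $p\ne2,3$, the smooth quartic $x^4+y^4+z^4+zw^3=0$ has the automorphism $(y,\zeta_4x,z,\zeta_3w)$ of order $24$.
\end{example}

\begin{proposition}\label{exist}
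For $p\nmid N$ the conditions of the Main Theorem are sufficient.
\end{proposition}

\begin{proof}
For every $N$ with $p\nmid N$ and $\phi(N)\le20$, \cite[Section 3]{Ke} gives a K3 surface over the prime field and an automorphism of order $N$ that multiplies the coordinates by $N$-th roots of unity. This covers part (3). Parts (1) and (2) follow from the examples above, except for $N=15$ and $p=2$. In that case $\FF_4\subset k$, and Example \ref{ex2} gives the order $30$.
\end{proof}

\section{The Tame Case}

In this section $g$ is tame, and we prove the following.

\begin{theorem}\label{tame}
The Main Theorem holds for $p\nmid N$.
\end{theorem}

In Lemmas \ref{none}--\ref{t24} we have $m>1$. So $X^g\subset X^{g^n}$ is finite, and \eqref{lef}, \eqref{cot} apply.

\begin{lemma}\label{none}
$\ord(g)\ne3.3,\ 2.8,\ 5.8$.
\end{lemma}

\begin{proof}
Suppose that $\ord(g)=3.3$. Then $\alpha_P,\beta_P$ have order $9$ and $\alpha_P^3\beta_P^3=1$. By \eqref{dist}, the trace of $c(\alpha_P)+c(\beta_P)$ to $\QQ(\zeta_3)$ is $3c(\alpha_P^3)+3c(\beta_P^3)=0$. The right side of \eqref{cot} has non-zero trace.

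Suppose that $\ord(g)=2.8$. Take $\zeta=\eta^2$ with $\eta=e^{\pi i/8}$, and put $C=\eta+\eta^{-1}$ and $d_P=(\alpha_P+\beta_P)/\eta$. Since $\alpha_P$ has order $16$, we have $d_P\in\{0,\pm\sqrt2,\pm2\}$. Formula \eqref{lef} becomes $\sum1/(C-d_P)=C$. As $C^2=2+\sqrt2$ and $C\notin\QQ(\sqrt2)$, it splits into
\[
\sum\frac1{C^2-d_P^2}=1,\qquad\sum\frac{d_P}{C^2-d_P^2}=0.
\]
Let $n_0,n_1,n_2$ count the points with $|d_P|=0,\sqrt2,2$. The terms of the first sum are $1-\frac{\sqrt2}2$, $\frac{\sqrt2}2$, $-1-\frac{\sqrt2}2$, so $n_1=2n_2+1$ is odd. The terms of the second are $0$, $\pm1$, $\pm(2+\sqrt2)$, so $n_1$ is even.

Suppose that $\ord(g)=5.8$, with $\zeta=e^{\pi i/4}$. The eigenvalues at a fixed point are $x\xi,y\xi^{-1}$, where $x^4=1$, $y$ has order $8$ and $\xi$ has order $5$. The trace of their contribution to $\QQ(\zeta_8)$ is $4c(x)+5c(-y)-c(y)$. We have $c(x)\in\{0,\pm i\}$, and $c(y),c(-y)$ are of the form $\pm i\pm i\sqrt2$ with opposite coefficients of $i\sqrt2$. So each point contributes $\pm6$ to the coefficient of $i\sqrt2$. But the right side of \eqref{cot} has trace $-8i\sqrt2$.
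\end{proof}

\begin{lemma}\label{t14}
If $\ord(g)=7.2$, then $\sqrt{-7}\in k$.
\end{lemma}

\begin{proof}
By Lemma \ref{local}, $g$ fixes each of the three points of $X^{g^2}$. The eigenvalues there are $\xi_P,-\xi_P^{-1}$, with three distinct primitive $7$-th roots $\xi_P$. By Lemma \ref{galois}, $\Gamma_7$ acts freely on the set of these three roots. So its order divides $3$.
\end{proof}

\begin{lemma}\label{t21}
If $\ord(g)=3.7$, then $\zeta_3\in k$.
\end{lemma}

\begin{proof}
Take $\zeta=e^{2\pi i/7}$. Each eigenvalue has the form $\omega\zeta^a$ with $\omega$ of order $3$. The trace of $c(\omega\zeta^a)$ to $\QQ(\zeta)$ is $3c(\zeta^{3a})-c(\zeta^a)$. Since $c(\zeta)+c(\zeta^2)+c(\zeta^4)=i\sqrt7$, its trace to $\QQ(\sqrt{-7})$ is $-4\left(\frac a7\right)i\sqrt7$. The right side of \eqref{cot} has trace $-4i\sqrt7$. So the Legendre symbols $\left(\frac a7\right)$ of the $2|X^g|$ eigenvalues add up to $1$, and an odd number of them vanish. Hence $\zeta_3$ and $\zeta_3^{-1}$ do not occur equally often as eigenvalues. By Lemma \ref{galois} they are not conjugate over $k$.
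\end{proof}

\begin{lemma}\label{t20}
If $\ord(g)=4.5$ or $2.10$, then $\zeta_4\in k$.
\end{lemma}

\begin{proof}
We have $\ord(g^2)=2.5$. Take its multiplier to be $\xi=e^{2\pi i/5}$. Let $n_1,n_2,n_3$ count the fixed points of $g^2$ with eigenvalues $\{-1,-\xi\}$, $\{-\xi^2,-\xi^4\}$, $\{-\xi^3,-\xi^3\}$. With $t_a=\tan(\pi a/5)$, formula \eqref{cot} for $g^2$ reads
\[
n_1t_1+n_2(t_2-t_1)-2n_3t_2=4\sin(2\pi/5)=t_1+t_2.
\]
Since $t_2/t_1=2+\sqrt5$, the number $n_2=2n_3+1$ is odd. So $g$ fixes an odd number of points of the second kind. Hence the two square roots $\pm i\xi$ of $-\xi^2$ do not occur equally often as eigenvalues of $g$. As $\zeta_5\in k$, Lemma \ref{galois} gives $\zeta_4\in k$.
\end{proof}

\begin{lemma}\label{t30}
If $\ord(g)=5.6$, then $\sqrt5\in k$.
\end{lemma}

\begin{proof}
Take $\zeta=e^{\pi i/3}$. By \eqref{lef} there is a fixed point. Its eigenvalues are $x\xi,y\xi^{-1}$, where $\xi$ has order $5$ and $\{x,y\}$ is $\{1,\zeta\}$, $\{\zeta^2,\zeta^5\}$ or $\{\zeta^3,\zeta^4\}$. Suppose that $\sqrt5\notin k$. Then $\Gamma_5=(\ZZ/5)^*$, and this pair has four distinct conjugates over $k$. They account for all of $X^g$, because $|X^{g^6}|=4$. By \eqref{dist}, formula \eqref{cot} becomes $-6(c(x)+c(y))=-2i\sqrt3$, that is, $c(x)+c(y)=i/\sqrt3$. But the three pairs give $i\sqrt3$, $-2i/\sqrt3$ and $-i/\sqrt3$.
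\end{proof}

\begin{lemma}\label{t24}
If $\ord(g)=8.3$ or $4.6$, then $k$ contains $\zeta_4$ or $\sqrt{-2}$.
\end{lemma}

\begin{proof}
Otherwise some $\gamma\in\Gamma_{24}$ inverts $\mu_8$ and fixes $\mu_3$. Write $\zeta=\epsilon\omega$ with $\epsilon=\pm1$ and $\omega=e^{2\pi i/3}$. The pairs of eigenvalues are of two kinds, $\{\xi,\epsilon\omega\xi^{-1}\}$ and $\{\omega^2\xi,\epsilon\omega^2\xi^{-1}\}$, with $\xi$ of order $8$. Let $n_1,n_2$ be their numbers. For $x^3=1$ the trace of $c(x\xi)$ to $\QQ(\omega)$ is $8c(x^8)-4c(x^4)=-12c(x)$. So \eqref{cot} gives $n_1-2n_2=2\epsilon$.

If $\epsilon=1$, then $|X^g|\le2$ and $(n_1,n_2)=(2,0)$. If $\epsilon=-1$, then $|X^g|\le4$, and $n_2$ is even because $\gamma$ fixes no pair. So $(n_1,n_2)=(2,2)$, and the two points of the second kind contribute $\sum_\xi c(\omega^2\xi)\in\QQ(\omega)$. In both cases $\gamma$ exchanges the two pairs of the first kind. These contribute
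\[
c(\epsilon\omega\xi)+c(\epsilon\omega\xi^{-1})=\frac{2(1-\omega^2)}{1\pm\sqrt2\,\omega+\omega^2}\notin\QQ(\omega),
\]
contradicting \eqref{cot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
By Proposition \ref{exist} only necessity remains, and we may assume $N>8$, $N\ne10,12$. If $m=1$, or if $m=2$ and $n$ is odd, then $\zeta_N\in k$, which implies the required condition. Lemma \ref{none} also excludes $3.6$ and $3.12$, by taking powers. By Proposition \ref{keum}(3) the remaining possibilities are
\[
\begin{array}{lll}
14=7.2,&15=5.3,\ 3.5,&20=5.4,\ 4.5,\ 2.10,\\
21=7.3,\ 3.7,&24=8.3,\ 4.6,\ 3.8,\ 2.12,&28=7.4,\\
30=5.6,\ 3.10,&42=7.6,\ 3.14,&60=5.12.
\end{array}
\]
In each case the condition follows from $\zeta_n\in k$ and Lemmas \ref{t14}--\ref{t24}, applied to $g$, $g^2$ or $g^3$.
\end{proof}

\section{Wild automorphisms and the cohomology}

From now on $p\mid N$. Then $p\le11$ by \cite[Theorem 2.1]{DK}, so the Main Theorem is proved for $p=0$ and $p>11$. Write $N=qN'$ with $q$ a power of $p$, and $g=vs$, where $v$ and $s$ are powers of $g$ of orders $q$ and $N'$. The multiplier of $s$ is $\zeta$, of order $n$. Put
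\[
u=v^{q/p},\qquad V=(1-u)H^2,\qquad R=\dim V.
\]
Thus $V$ is the sum of the $\Phi_d$-parts with $q\mid d$, and $0<R\le21$.

\begin{lemma}
If $N\in\Ord(k)$, there is a finite field $k'$ such that $N\in\Ord(k')$ and $k'\cap\FF_p(\zeta_{N'})$ embeds in $k$.
\end{lemma}

\begin{proof}
Spread out $(X,g)$ over a smooth $\FF_p$-subalgebra $A\subset k$, so that $g$ has order $N$ on every fibre. Let $\FF$ be the algebraic closure of $\FF_p$ in $A$. By the Lang--Weil estimate, $\operatorname{Spec}A$ has a point over the extension $k'/\FF$ of any large prime degree.
\end{proof}

All conditions of the Main Theorem concern subfields of $\FF_p(\zeta_{N'})$. So in proving their necessity we assume that \emph{$k$ is finite}.

Let $L$ be the N\'eron--Severi lattice of $X_{\bar k}$, let $W=W(\bar k)$, and let $H$ be the second crystalline cohomology, with Frobenius $F$. We use the following standard facts \cite{Il,Ka,Og}. The lattices $H^2(X_{\bar k},\ZZ_\ell(1))$ and $H$ are unimodular. The lattice $L\otimes\ZZ_\ell$ is primitive in the first, and $L\otimes\ZZ_p$ is primitive in $H^{F=p}$. If $X$ has finite height, the slopes give an orthogonal decomposition
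\[
H=(H_{<1}\oplus H_{>1})\perp H_1,\qquad H_1=H^{F=p}\otimes W.
\]
Here $H_{>1}$ is dual to $H_{<1}$, the isocrystal $H_{<1}[1/p]$ is simple, and $H_{<1}$ surjects onto $H^2(X,\mathcal O_X)$. Otherwise $X$ is supersingular. By the Tate conjecture \cite{MP,KMP,IIK}, $L$ spans the part of $H^2(1)$ on which the eigenvalues of the Frobenius of $k$ are roots of unity. In particular a supersingular $X$ has $\rank L=22$, and then $pL^*\subset L$.

For odd $p$ the next proposition goes back to Ogus, Nygaard and Jang \cite{Og,Ny,Ja}; see also \cite[Section 3]{OS}. We give the argument because we need it for $p=2$ as well.

\begin{proposition}\label{crys}
\begin{enumerate}
\item If $X$ is supersingular, then $L^*/L\ne0$, and $g$ acts on it semisimply with primitive $n$-th roots of unity as eigenvalues. Moreover $-1$ is a power of $p$ modulo $n$.
\item If $X$ has finite height, the order $r$ of $g$ on $H_{<1}$ has the form $p^bn$, and the eigenvalues of $g$ on $H_{<1}$ are all the conjugates over $\QQ_p$ of some $\zeta_r$. So $a_r\ge1$, and $a_r\ge2$ if $-1$ is a power of $p$ modulo $n$. For $d\ne r$ the $\Phi_d$-part is spanned by elements of $L$.
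\end{enumerate}
\end{proposition}

\begin{proof}
(1) The subspace $K=H/(L\otimes W)$ of $A=(L^*/L)\otimes\bar k$ satisfies $K^\perp=K$. The operator $F/p$ induces on $A$ the Frobenius $\varphi$ of $\bar k$. By Mazur's description of the Hodge filtration, $K/(K\cap\varphi^{-1}K)\cong H^2(X,\mathcal O_X)$. By primitivity, $K$ contains no non-zero $\varphi$-stable subspace.

Put $K_j=K\cap\varphi^{-1}K\cap\dots\cap\varphi^{-j}K$. Then $K_j=0$ for large $j$, and $\varphi^j$ embeds $K_j/K_{j+1}$ in the line $K/K_1$. So the last non-zero $K_j$ is a line $\bar ke$, the vectors $e,\varphi e,\dots,\varphi^je$ form a basis of $K$, and $\varphi^je$ generates $K/K_1$. Hence $ge=\theta e$ with $\theta$ of order $n$. The span of all $\varphi^ie$ is $A$, because its orthogonal complement is a $\varphi$-stable subspace of $K$. So $A$ is spanned by eigenvectors with eigenvalues $\theta^{p^i}$. By duality $\theta^{-1}$ is one of them.

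(2) The endomorphisms of $H_{<1}[1/p]$ form a division algebra over $\QQ_p$, in which $g$ generates a field $\QQ_p(\zeta_r)$. The eigenvalue on the quotient $H^2(X,\mathcal O_X)$ has order $n$, so $r=p^bn$. If $-1$ is a power of $p$ modulo $n$, then $\zeta_r^{-1}$ is conjugate to $\zeta_r$, and $\zeta_r$ occurs on $H_{>1}$ too.

Let $d\ne r$. By \cite{KM}, the characteristic polynomial of the Frobenius of $k$ on the $\Phi_d$-part is rational and can be computed in crystalline cohomology. All its roots have slope $1$. Divided by $|k|$, they are algebraic integers all of whose conjugates have absolute value $1$, hence roots of unity. Now apply the Tate conjecture.
\end{proof}

We call $g$ \emph{transcendental} if $X$ has finite height and $u$ is non-trivial on $H_{<1}$, that is, $r=qn$. Otherwise we call $g$ \emph{algebraic}. By the proposition,
\begin{equation}\label{alg}
\begin{gathered}
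g\text{ is algebraic if }a_{qn}=0,\\
\text{and also if }a_{qn}=1\text{ and }-1\text{ is a power of }p\text{ modulo }n.
\end{gathered}
\end{equation}

A lattice is \emph{root-free} if it is even, negative definite, and has no vector of square $-2$. By Riemann--Roch, a sublattice of $L$ orthogonal to an ample class is root-free, as in \cite{Ni}.

\begin{lemma}\label{pack}
The determinant of a root-free lattice satisfies the following bounds.
\[
\begin{array}{c|ccccccccccc}
\rank&1&2&3&4&5&6&7&8,\dots,12&13,14&15,16&17,18\\ \hline
|\det|\ge&4&12&28&58&100&150&200&250&160&86&36
\end{array}
\]
\end{lemma}

\begin{proof}
Unit balls centred at the lattice points form a packing of centre density $|\det|^{-1/2}$. Apply the upper bounds for the centre density in \cite[Appendix C]{CE}. For instance, these are $0.06279$, $0.10738$ and $0.16503$ in dimensions $12$, $16$ and $18$.
\end{proof}

\begin{lemma}\label{det}
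Let $w\ne1$ be a power of $v$. If $X$ has finite height, assume that $w$ is trivial on $H_{<1}$. Then $S_w=(L^w)^\perp\subset L$ is root-free and spans $(1-w)H^2$, and $(1-w)S_w^*\subset S_w$. In particular $|\det S_w|\le\det(1-w|S_w)$.
\end{lemma}

\begin{proof}
The first two assertions follow from Propositions \ref{keum}(1) and \ref{crys}. Let $x\in S_w^*$. If $X$ is supersingular, $x$ is the projection of some $y\in L^*$, and $(1-w)x=(1-w)y\in L$ because $w$ is trivial on $L^*/L$. If $X$ has finite height, argue in the same way at each prime, taking $y$ in the unimodular lattice $H^2(X_{\bar k},\ZZ_\ell(1))$ or $H_1$.
\end{proof}

For algebraic $g$ put $S=S_u$. It has rank $R$, and $S^*/S\cong(\ZZ/p)^\lambda$ with $\lambda\le R/(p-1)$. Let $B\subset H$ be the sum of the eigenspaces of $s$ for the eigenvalues that are not primitive $n$-th roots of unity. It is unimodular because $s$ is tame, and $\rank B\le22-\phi(n)$ by Proposition \ref{crys}.

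\begin{lemma}\label{bounds}
Let $g$ be algebraic.
\begin{enumerate}
\item $R\ge8$ and $R\ge2(p-1)$. If $p=3$, then $R\ge12$.
\item If $p=2$ and $R\le14$, then $\lambda\ge8$. If $p\le3$, then $R+\lambda\ge16$.
\item If $X$ has finite height, then $R+\lambda\le\rank H_1$.
\item If $a_{qn}=0$, then $R+\lambda\le\rank B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), compare $p^\lambda$ with Lemma \ref{pack}. If $S\otimes W$ is primitive in a unimodular $W$-lattice, then $\lambda$ is at most the rank of its orthogonal complement. This gives (3). If $a_{qn}=0$, then $S\otimes W\subset B$. This inclusion is primitive, because by Proposition \ref{crys} we have $B\subset L\otimes W$ in the supersingular case and $B\subset H_1$ otherwise.
\end{proof}

We now bring in the fixed points of the tame powers of $g$.

\begin{lemma}\label{char}
Let $h$ be a tame power of $g$.
\begin{enumerate}
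\item If $u$ acts trivially on $X^h$, then $\Tr(h|V)=0$.
\item Let $h$ have prime order $\ell$ with $\ell^2\nmid N$, and let $d>1$ divide $N/\ell$. Then a character of order $d$ of $\langle g^\ell\rangle$ has multiplicity $a_d-a_{\ell d}$ in the virtual representation $H^*(X^h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition \ref{DL}, $\Tr(u^jh|H^2)$ does not depend on $j$. Average over $j$.

(2) For $x\in\langle g^\ell\rangle$, Proposition \ref{DL} applied to both sides gives $\Tr(xh|H^*(X))=\Tr(x|H^*(X^h))$. Expand the left side, using that the primitive $\ell$-th roots of unity have sum $-1$.
\end{proof}

\begin{lemma}\label{quot}
Let $h$ be a tame symplectic power of $g$, of order $m_0\ge3$. Assume that $u$ fixes every point with non-trivial stabilizer in $\langle h\rangle$, and that $-1$ is a power of $p$ modulo $n$. Then $g$ is transcendental, $R=m_0\dim V^h$, and $\Phi_{qn}^2$ divides the characteristic polynomial of $g$ on $V^h$. In particular
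\[
m_0\,\phi(qn)\le10.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{char}(1), $\dim V^h=R/m_0\le7$. Let $Y$ be the K3 surface resolving $X/\langle h\rangle$. The automorphism $\bar g$ induced on $Y$ has the same $q$ and $n$ as $g$. Each chain of exceptional curves is preserved by $u$. It is not reversed, because $u$ commutes with $h$ and so acts trivially on the local class group, which is the character group of the stabilizer. Hence the space $V$ attached to $\bar g$ is $V^h$. By Lemma \ref{bounds}(1), $\bar g$ is transcendental, and \eqref{alg} gives the factor $\Phi_{qn}^2$. Finally, the slope $<1$ part for $Y$ embeds equivariantly in that for $X$, so $g$ is transcendental.
\end{proof}

The remaining lemmas of this section are common to $p=2$ and $p=3$. By Lemma \ref{local}, the assumption on fixed points in Lemma \ref{quot} always holds for $m_0=7$, and holds for $m_0=5$ if $q\ne2$.

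\begin{lemma}\label{seven}
If $(p,N)=(3,21)$, $(2,28)$ or $(2,42)$, then $g^{N/7}$ is non-symplectic, and so $\zeta_7\in k$.
\end{lemma}

\begin{proof}
Otherwise $n=1,1,3$ respectively, and $7\phi(qn)=14$ contradicts Lemma \ref{quot}.
\end{proof}

\begin{lemma}\label{five}
If $(p,N)=(3,15)$ or $(2,20)$, then $\FF_{p^2}\subset k$.
\end{lemma}

\begin{proof}
We must show $\Gamma_5\subset\{\pm1\}$, and may assume that $s$ is symplectic. By Lemma \ref{quot}, $r=q$, $\dim V^s=4$ and $R=20$. So $H_{<1}\oplus H_{>1}$ has rank $4$ and lies in $H^s$, which has rank $6$. It follows that $H^u=H_1^s$ is unimodular of rank $2$. By Proposition \ref{crys}, $L^u\otimes W=H^u$. As $u$ has order $p$, the lattice $L^u$ is unimodular at the other primes too. So $L^u$ is a hyperbolic plane, and $L=L^u\oplus T$ with $T$ root-free.

Let $A\in L^u$ be ample. Choose an isotropic basis $e,e'$ of $L^u$ with $ee'=1$ and $0<eA<e'A$. The class $\delta=e'-e$ is effective, and has a component $C$ with $C\delta<0$, so $C^2=-2$. Write $C=xe+ye'+z$ with $z\in T$. If $z\ne0$, then $2xy=-2-z^2\ge2$; so $x,y\ge1$ and $CA>\delta A$, which is absurd. Hence $C=\delta$.

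Thus $C$ is the only smooth rational curve with class in $L^u$, and it is stable under $s$ and the Galois group. Since $X^s$ is finite, $s$ has two fixed points on $C$. Its eigenvalues along $C$ at these points form a Galois-stable pair $\{\zeta_5,\zeta_5^{-1}\}$.
\end{proof}

\begin{lemma}\label{split}
Let $(p,N)=(2,40)$, $(2,60)$ or $(3,60)$, and $a_N=1$. Let $M\subset L$ be the sublattice orthogonal to the $\Phi_N$-part. If $\rank M=6$, then $p$ divides $\det M$.
\end{lemma}

\begin{proof}
Suppose not. For a prime $\ell\ne p$, the $\ell$-part of $M^*/M$ is killed by $\Phi_N(g)$, since the $\ell$-adic cohomology is unimodular. It is also killed by a product of operators $\Phi_d(g)$ with $d\mid N$ and $\phi(d)\le4$. Modulo $\ell$, the polynomials $\Phi_N$ and $\Phi_d$ are coprime unless $N/d$ is a power of $\ell$. This forces $\ell=5$ and $d=N/5\in\{8,12\}$. So $M^*/M$ is a $5$-group.

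Modulo $5$, both $\Phi_8$ and $\Phi_{12}$ are products of two distinct irreducible factors, whose roots are exchanged by inversion. Hence $M^*/M$ is the direct sum of two totally isotropic subgroups. Either of them gives an even unimodular lattice of signature $(1,5)$, which does not exist.
\end{proof}

\begin{lemma}\label{sixty}
If $p\le3$ and $N=60$, then $5\mid n$ and $n\ne N'$.
\end{lemma}

\begin{proof}
If $5\nmid n$, then $(p,n)=(2,3)$ or $(3,4)$, and $5\phi(qn)=20$ contradicts Lemma \ref{quot}. Suppose that $n=N'$, so $(p,n)=(2,15)$ or $(3,20)$. Modulo $n$, the prime $p$ has order $4$, and $-1$ is not a power of $p$. By Proposition \ref{crys}, $X$ has finite height and $\rank H_1\le14$. By Lemma \ref{bounds}, $g$ is transcendental, so $r=60$. Then $H_{<1}\oplus H_{>1}$ has rank at least $16$ and is the whole $\Phi_{60}$-part. So $L\otimes W=H_1$ is unimodular of rank $6$, contradicting Lemma \ref{split}.
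\end{proof}

\section{The cases: $p=11$, $7$, $5$}

\begin{theorem}
The Main Theorem holds for $p=11,7,5$.
\end{theorem}

By \cite[Theorem 1.5]{Ke}, a wild order is $pN'$, where $N'\in\{1,2,3,6\}$ if $p=11$, $N'\in\{1,2,3,4,6\}$ if $p=7$, and $N'\in\{1,2,3,4,6,8\}$ if $p=5$. Since $\zeta_6\in\FF_7$ and $\zeta_4\in\FF_5$, the theorem follows from the next two lemmas and Example \ref{ex5}.

\begin{lemma}
If $(p,N)=(11,33)$, $(7,28)$ or $(5,40)$, then $n=N'$, and so $\zeta_{N'}\in k$.
\end{lemma}

\begin{proof}
Otherwise the power $h$ of $s$ of prime order is symplectic. Then $(1-h)H^2$ has dimension $12$, $8$, $8$ respectively, which is less than $\phi(N)$. So $a_N=0$ and $h$ is trivial on $V$. By \eqref{alg} and Lemma \ref{bounds}(1), applied to $u$, we have $R\ge2(p-1)$. Therefore
\[
|X^{uh}|=\Tr(uh|H^*(X))=|X^h|-\frac{pR}{p-1}\le8-2p<0.\qedhere
\]
\end{proof}

\begin{lemma}
If $p=5$ and $N=30$, then $\zeta_3\in k$.
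\end{lemma}

\begin{proof}
We may assume that $h=g^{10}$ is symplectic. By Lemma \ref{quot}, applied to $g^2$, the action of $u$ on the six points of $X^h$ is non-trivial. So it is a $5$-cycle with one fixed point $P$, which is defined over $k$. Since $s$ commutes with the $5$-cycle, it fixes all six points. So $s$ is not symplectic, and $n=2$. Its eigenvalues at $P$ are $\xi,-\xi^{-1}$ with $\xi$ of order $3$. This pair is Galois-stable, so $\xi\in k$.
\end{proof}

\begin{example}\label{ex5}
The following are the examples of \cite[Sections 7--9]{Ke}.
\[
\begin{array}{c|c|l|l}
p&N&\text{surface}&\text{automorphism}\\ \hline
11,7&6p&y^2=x^3+t^p-t&(t+1,\zeta_3x,-y)\\
7,5&4p&y^2=x^3+(t^p-t)x&(t+1,-x,\zeta_4y)\\
5&30&y^2=x^3+(t^5-t)^2&(t+1,\zeta_3x,-y)\\
5&40&w^2=z(y^5-yx^4+z^4x)&(x,x+y,\zeta_8^2z,\zeta_8w)
\end{array}
\]
For $p=11$ the cube of the first automorphism has order $22$ and is defined over $\FF_{11}$. On the third surface, $t\mapsto t+1$ commutes with translation by the $3$-torsion section $(0,t^5-t)$. This gives the order $15$ over $\FF_5$.
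\end{example}

\section{The case: $p=3$}

\begin{theorem}\label{three}
The Main Theorem holds for $p=3$. The wild orders over $\bar k$ are $9$, $18$ and $3N'$ with $N'=1,2,4,5,7,8,10,11,14,16,22$.
\end{theorem}

We have $\phi(N')\le20$, and $\Ord(k)$ is closed under taking divisors. So Lemmas \ref{3big}--\ref{36} leave only the orders listed. The conditions on $k$ follow from Lemma \ref{five} for $N=15,30$, from Lemma \ref{seven} for $N=21,42$, from Lemma \ref{324} for $N=24$, and from Theorem \ref{tame}, applied to $s$, for $N=33,48,66$. Example \ref{ex3} gives existence.

\begin{lemma}\label{3big}
$N\ne3N'$ for $N'=13,17,19,20,25,28,32,44$.
\end{lemma}

\begin{proof}
Let $N'\ne20$. Then $n=N'$ by Proposition \ref{keum}(3) and Lemma \ref{seven}. Since $\phi(n)\ge12$, we have $a_{3n}=0$ and $\rank B\le10$. This contradicts \eqref{alg} and Lemma \ref{bounds}.

Let $N=60$. By Lemma \ref{sixty}, $5\mid n$ and $h=g^{30}$ is symplectic. The $(-1)$-eigenspace of $h$ has dimension $8$, and is the sum of the $\Phi_4$-, $\Phi_{12}$- and $\Phi_{20}$-parts.

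If $a_{20}=1$, then $u$ is trivial on this eigenspace. So $|X^{uh}|=8-3R/2$ and $R\le4$. Then $g$ is transcendental by Lemma \ref{bounds}(1), which is impossible because $\phi(qn)\ge8$.

If $a_{20}=0$, then $f=g^{12}$ is trivial on this eigenspace, so $\Tr(fh|H^*(X))<8$. Hence $f$ has an orbit of length $5$ in $X^h$. The automorphism $g^{15}$ fixes these five points, with the same eigenvalues at each. But it has four fixed points if it is symplectic. Otherwise $\ord(g^{15})=2.2$, and by Lemma \ref{local}(2) it would fix at least ten of the eight points of $X^h$.
\end{proof}

\begin{lemma}
$N\ne27,45,63,99$.
\end{lemma}

\begin{proof}
If $N=27$, then $a_{27}=1$ and $a_9=0$, and $g$ is algebraic by \eqref{alg}. Lemma \ref{det} applies to $w=g^3$ and gives a root-free lattice of rank $18$ with $|\det|\le27$. This contradicts Lemma \ref{pack}.

Let $N=9\ell$ with $\ell=5,7,11$. Then $a_N=0$, so $s$ is trivial on $V$ and $\dim(H^2)^s\ge7$. By Proposition \ref{keum}(2), $n=\ell$. So $g$ is algebraic, $R\in\{12,18\}$, and $R+\lambda\le\rank B\le23-\ell$. By Lemma \ref{pack}, $\lambda\ge6$ if $R=12$, and $\lambda>0$ if $R=18$. Hence $R=12$, $\ell=5$ and $\rank B=18$. Thus $a_{15}=0$ and $a_3\le2$, and $r=5$ if $X$ has finite height. By Lemma \ref{det}, $S_v$ has rank $12+2a_3$ and $|\det S_v|\le3^{2+a_3}\le81$. This again contradicts Lemma \ref{pack}.
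\end{proof}

\begin{lemma}\label{36}
$N\ne36$.
\end{lemma}

\begin{proof}
Let $h=g^{18}$. Suppose that $h$ is symplectic. Then $u$ is trivial on the eight points of $X^h$, so $\Tr(h|V)=0$ by Lemma \ref{char}. Hence $a_{36}>0$, although the $(-1)$-eigenspace of $h$ has dimension $8$. So $n=4$. By \eqref{lef} applied to $s$, the set $X^h$ is non-empty. Hence $X/\langle h\rangle$ is a smooth rational surface, with an automorphism of order $18$.

We show that no such automorphism exists in characteristic $3$ (cf.\ \cite{Do}). By the theory of minimal models \cite{Is}, we may assume that it preserves a conic bundle or acts on a del Pezzo surface. In characteristic $3$, an element of $\mathrm{PGL}_2$ of finite order divisible by $3$ has order $3$. Applied to the base and to the generic fibre, this excludes conic bundles.

The groups $\mathrm{PGL}_2$ and $\mathrm{PGL}_3$ have no element of order $9$. Neither has an extension of $S_3\times S_2$ by a torus. This excludes del Pezzo surfaces of degree $\ge6$, and those of degree $2$, which are double planes. In degrees $3,4,5$ the automorphism group embeds in $W(E_6)$, which has no element of order $18$.

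In degree $1$ the surface is $y^2=x^3+A_2x^2+A_4x+A_6$ with $\deg A_j\le j$. In a suitable coordinate $t$, an element of order $9$ has the form $(t,x,y)\mapsto(t+1,x+b(t),y)$ with $\deg b=2$. Its cube is $x\mapsto x+\delta$ for a constant $\delta\ne0$, which forces $A_2=0$ and $A_4=-\delta^2$. Then $A_6(t)-A_6(t+1)=b^3-\delta^2b$. The left side has degree at most $5$, and the right side has degree $6$.
\end{proof}

\begin{lemma}\label{324}
If $N=24$, then $4\mid n$. Hence $k$ contains $\FF_9$, and with it $\zeta_8$.
\end{lemma}

\begin{proof}
Otherwise $\ord(s)=8.1$ or $4.2$, and $h=s^2$ is symplectic of order $4$. On $X^{h^2}\setminus X^h$ the automorphism $s$ acts as a $4$-cycle, so $u$ acts trivially. If $u$ acted non-trivially on $X^h$, then $s$ would fix all four points of $X^h$, three of them with the same eigenvalues. Proposition \ref{keum}(2) and Lemma \ref{local}(2) exclude this. So $u$ is trivial on $X^{h^2}$.

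By Lemma \ref{char}(1), $V$ is a multiple of the regular representation of $\langle s\rangle$. So $s$ has both eigenvalues $\pm1$ on $V^h$. But by Lemma \ref{quot} the characteristic polynomial of $g$ on $V^h$ is $\Phi_{3n}^2$, and so $s$ is a scalar on $V^h$.
\end{proof}

\begin{example}\label{ex3}
The last column lists the singularities of the Weierstrass model, which lie over $t=0,\infty$.
\[
\begin{array}{c|l|l|l}
N&y^2=&g(t,x,y)&\\ \hline
18&x^3-x+t^7-t^5&(t+1,\,x-t^2-t,\,-y)&E_8\\
42,24,66&x^3-x+t^e,\ e=7,8,11&(\zeta_et,\,x+1,\,-y)&E_8,\ E_6,\ \text{none}\\
48&x^3-t^6x+t&(\zeta_{16}^2t,\,\zeta_{16}^6(x+t^3),\,\zeta_{16}y)&D_4
\end{array}
\]
In the first row $g^3=(t,x+1,-y)$. Next consider $y^2=x^3-x+t^e+t^{-e}$ for $e=4,5$, whose singularities are $2A_2$ and none. Let $\mu_e\rtimes\{\pm1\}$ act by $t\mapsto\xi t^{\pm1}$. Lemma \ref{twist} with $e=4$ and $f=(t,x+1,y)$ gives the order $12$ over $\FF_3$. With $e=5$ and $f=(t,x+1,-y)$ it gives the order $30$ over $\FF_9$. The existence of the order $66$ in characteristics $3$ and $2$ was observed by Sch\"utt; see \cite{Ke2}.
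\end{example}

\section{The case: $p=2$}

\begin{theorem}\label{two}
The Main Theorem holds for $p=2$. The wild orders over $\bar k$ are $8$, the numbers $4N'$ with $N'=1,3,5,7,9,11$, and the numbers $2N'$ with $N'$ odd and $\phi(N')\le20$.
\end{theorem}

Lemmas \ref{2big}--\ref{8l} leave only the orders listed. The conditions on $k$ follow from Theorem \ref{tame}, applied to $s$, together with Lemma \ref{five} for $N=20$ and Lemma \ref{seven} for $N=28,42$. Examples \ref{small} and \ref{ex2} give existence.

We use two facts about lattices. First, if $g$ is algebraic and $q\ge4$, then $S$ has an isometry with square $-1$; so $|\det S|$ is a square and $\lambda$ is even. Second, up to sign, the only non-zero definite unimodular lattices of rank at most $12$ without vectors of square $\pm1$ are $E_8$ and $D_{12}^+$. Their isometry groups are the Weyl groups $W(E_8)$ and $W(D_{12})$ \cite[Chapter 16]{CS}.

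\begin{lemma}\label{2big}
$N\ne88$, and $N\ne4N'$ for $N'=13,15,17,19,21,25,27,33$.
\end{lemma}

\begin{proof}
If $n=N'$ and $N\ne60$, then $a_{qn}=0$ and $\rank B\le12$, contradicting \eqref{alg} and Lemma \ref{bounds}. By Proposition \ref{keum}(3) and Lemmas \ref{seven} and \ref{sixty}, there remains the case $N=12\ell$, $\ord(s)=3.\ell$, with $\ell=5$ or $7$.

Let $h$ and $f$ be powers of $g$ of orders $3$ and $\ell$. Then $h$ is symplectic, so $\dim(1-h)H^2=12$ and $a_{12\ell}=0$. Apply Lemma \ref{char}(2) to the six points of $X^h$. We get $a_{4\ell}=0$ and $a_4-a_{12}=\epsilon$, where $\epsilon\le1$ is the number of orbits of $g$ of length $4$ in $X^h$. So $R=6a_{12}+2\epsilon$.

By \eqref{alg} and Lemma \ref{bounds}, applied to $g^3$, we have $8\le R$ and $R+\lambda\le\dim(H^2)^f\le18$. Since $\lambda\ge8$ for $R\le14$, and $\lambda>0$ for $R=18$, this forces $R=8$, $\epsilon=1$ and $\dim(H^2)^f\ge16$. So $\Phi_\ell$ occurs only once in the characteristic polynomial of $f$, and $h$ is trivial on $(1-f)H^2$. Hence $|X^{fh}|=6-\ell$. Thus $\ell=5$, and $f$ has an orbit of length $5$ in $X^h$. This is incompatible with $\epsilon=1$.
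\end{proof}

\begin{lemma}
$N\ne16$.
\end{lemma}

\begin{proof}
If $a_{16}=1$, then $g$ is algebraic and $R=\lambda=8$. So $S(\frac12)$ is unimodular without vectors of square $-1$, hence is $E_8$. But $\zeta_{16}$ is not an eigenvalue of any element of $W(E_8)$, since $16$ divides none of the degrees of this group.

Let $a_{16}=2$ and $M=L^u$. If $g$ is transcendental, then $H_{<1}\oplus H_{>1}$ is the whole $\Phi_{16}$-part and $M\otimes W=H_1$. So $M$ is even unimodular of signature $(1,5)$, which is impossible. Hence $g$ is algebraic, and $\lambda\ge8$ by Lemma \ref{pack} and parity. By Lemma \ref{bounds}(3), $X$ is supersingular.

The lattice $M$ has signature $(1,5)$. By Proposition \ref{crys}, $g$ is trivial on the $2$-elementary group $L^*/L$. So $(1+u)L^*\subset L$, whence $2M^*\subset M$. The group $J=L/(M\oplus S)$ embeds in $M^*/M$, so $|J|\le2^6$. It also embeds in $A=S^*/S$. Its image contains $(1-g)A$, because $(1-g)L^*\subset L$. The index of $(1-g)A$ in $A$ is at most $\det(1-g|S)=4$, and $|A|\ge2^8$. Therefore
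\[
M^*=\tfrac12M,\qquad M^*/M\cong J\cong(1-g)A.
\]
So $M(\frac12)$ is unimodular, and for every $x\in M$ there is $z\in S^*$ with $\frac12x+(1-g)z\in L$. Since $2z\in S$, the square $((1-g)z)^2=2z^2-2z\cdot gz$ is an integer. Hence $4\mid x^2$, and $M(\frac12)$ is even. This is again impossible in signature $(1,5)$.
\end{proof}

\begin{lemma}\label{8l}
$N\ne8\ell$ for $\ell=3,5,7$.
\end{lemma}

\begin{proof}
If $s$ is symplectic, then $|X^s|<8$. So $u$ is trivial on $X^s$, and $\ell\phi(8)>10$ contradicts Lemma \ref{quot}. Hence $n=\ell$.

The pair $(X_{\bar k},s)$ lifts to $W$, by the following standard argument (cf.\ \cite{Se,Ja2}). At each infinitesimal step the liftings of $X$ form an affine space under $H^1(X,T_X)$, on which the tame automorphism $s$ has a fixed point. The obstruction to lifting an invariant ample class lies in $H^2(X,\mathcal O_X)^s=0$. So the formal lifting is algebraic. The fixed scheme of $s$ is smooth and proper over $W$. From \cite[Theorem 0.1]{AST} and \cite[Section 4]{AS} we therefore obtain the following.
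\begin{itemize}
\item $X^s$ has $((\ell-2)\rho-2)/(\ell-1)\le13$ isolated points, where $\rho=\dim(H^2)^s$.
\item $X^s$ contains at most six curves. At most one of them, $C$, has positive genus $\gamma$. We have $\gamma\le5$, and if $\gamma=5$, then $C$ is hyperelliptic.
\end{itemize}

\smallskip\noindent
Claim: $\zeta_8$ is not an eigenvalue of $v$ on $H^1(C)$.

Otherwise $v$ has order $8$ on $C$, and $\gamma\ge2$. The curve $C$ is not hyperelliptic, because $\mathrm{PGL}_2(\bar k)$ has no element of order $4$. So $\gamma\le4$. Let $\gamma'$ be the genus of $C/\langle v\rangle$. Then $2\gamma-2$ equals $8(2\gamma'-2)$ plus the sum of the degrees of the conductors of the characters of $\langle v\rangle$. If $\gamma'\ge2$, then $\gamma\ge9$. If $\gamma'=1$, the cover is ramified and the four faithful characters have conductor of degree $\ge2$, so $\gamma\ge5$. If $\gamma'=0$, some point is totally ramified. By Artin--Schreier--Witt theory the characters of orders $2,4,8$ have conductors at least $2,3,5$ there, so $\gamma\ge7$. This proves the claim.

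\smallskip
By Lemma \ref{char}(2), $a_8-a_{8\ell}$ is now the number of orbits of length $8$ among the isolated points of $X^s$. This number is $0$ or $1$. If it is $1$, the formula for the number of isolated points gives $22-\rho<\phi(8\ell)$. Then $a_{8\ell}=0$ and $R=4$, contradicting \eqref{alg} and Lemma \ref{bounds}. So $a_8=a_{8\ell}$ and $R=4\ell a_8$. Hence $a_8=1$ and $\ell\le5$.

Let $\ell=5$. Then $B$ has rank $6$ and is the orthogonal complement of the $\Phi_{40}$-part. By Proposition \ref{crys}, $B=L^s\otimes W$. As $B$ is unimodular, this contradicts Lemma \ref{split}.

Let $\ell=3$. By \eqref{alg}, $g$ is algebraic, and $v$ has characteristic polynomial $(x^4+1)^3$ on $S$. The lattice $S^*(2)$ is integral. Its discriminant group $\frac12S/S^*$ is an $\FF_2$-space of even dimension $12-\lambda$, with a non-degenerate symmetric bilinear form. If this space is non-zero, its isotropic vectors form a non-zero $v$-stable subspace, in which $v$ fixes a non-zero vector. By induction there is a $v$-stable lattice $M$, with $S^*\subset M\subset\frac12S$, such that $M(2)$ is unimodular. Since $2M\subset S$ is root-free, $M(2)$ has no vector of square $-1$. So it is $D_{12}^+$, and $v\in W(D_{12})$. But a signed permutation with characteristic polynomial $(x^4+1)^3$ consists of three negative $4$-cycles. It changes an odd number of signs, and so is not in $W(D_{12})$.
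\end{proof}

\begin{example}\label{ex2}
(1) The Weierstrass model $y^2+y=x^3+\epsilon x+t^e$, with $\epsilon\in\{0,1\}$, has one singular point, of type $E_8$ or $D_4$, for $e=7$ or $9$, and is smooth for $e=11$. For $\epsilon=1$ the automorphism $(\zeta_et,x+1,y+x)$ gives the orders $28,36,44$. For $\epsilon=0$ and $e=7,11$, the automorphism $(\zeta_et,\zeta_3x,y+1)$ gives the orders $42,66$.

(2) The model $y^2+y=x^3+\epsilon x+t^e+t^{-e}$ has singularities $2D_4$ for $e=3$, and is smooth for $e=5$. Apply Lemma \ref{twist}, with $\mu_e\rtimes\{\pm1\}$ acting by $t\mapsto\xi t^{\pm1}$. For $\epsilon=1$ and $f=(t,x+1,y+x)$ we get the order $12$ over $\FF_2$ and the order $20$ over $\FF_4$. For $\epsilon=0$, $e=5$ and $f=(t,\zeta_3x,y+1)$ we get the order $30$ over $\FF_4$.

(3) On the following Weierstrass models and double planes, $\mu_{N/2}$ acts diagonally with the given weights on $(t,x,y)$, respectively on $(x,y,z,w)$. It commutes with the inversion, respectively with the covering involution.
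\[
\begin{array}{c|l|l|l}
N&\text{surface}&\text{weights}&\text{singularities}\\ \hline
26&y^2+t^2y=x^3+t^7x&(3,4,6)&E_6+A_1\\
34&y^2+ty=x^3+t^7x&(3,2,3)&A_2+A_1\\
54&y^2+t^5y=x^3+t&(3,1,15)&A_2\\
38&w^2+y^3w=x^5z+xyz^4&(1,0,-5,0)&A_1\\
50&w^2+x^3w=xy^5+yz^5&(0,-5,1,0)&\text{none}\\
14&w^2+xyzw=x^5y+y^5z+z^5x&(1,2,4,0)&\text{none}
\end{array}
\]
This gives the order $N$ over $\FF_2(\zeta_{N/2})$. On the last surface the cyclic permutations of $x,y,z$ realize $G=\{1,2,4\}$, which is $\Gamma_7$ for $k=\FF_2$. So Lemma \ref{twist} gives the order $14$ over $\FF_2$.
\end{example}

\end{document}
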